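\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ct}{ct}

\title{On positive binomial sums and constant terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Garrabrant and Pak conjectured that the Catalan numbers are not the diagonal of an $\N$-rational function or, equivalently, not a sign-free multiple sum of products of binomial coefficients. We prove this conjecture, even when positive real weights are allowed. More generally, we determine the representations of connected reductive groups whose tensor invariants are counted by such a sum, and we give a sharp bound on the dominant singularity of any such sum with an algebraic generating function. In the opposite direction, we show that two integral factorial ratios, one of them Chebyshev's, are not constant terms in any number of variables.
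\end{abstract}

\maketitle

\section{Introduction}

Enumerative combinatorics is full of formulae with alternating signs, and one often wants to know whether the signs can be removed. This paper compares two kinds of formulae. A sequence is a \emph{constant term} if its $n$-th term is the constant coefficient $\ct(WK^n)$, where $W$ and $K$ are complex Laurent polynomials in any number of variables. It is a \emph{positive binomial sum} if it is a multiple sum of products of binomial coefficients and powers of positive reals (Definition~\ref{def:pbs}). For example, the Catalan numbers are a constant term:
\begin{equation}\label{eq:cat}
C_n=\binom{2n}{n}-\binom{2n}{n+1}=\ct\bigl((1-x)(x+2+x^{-1})^n\bigr).
\end{equation}

Garrabrant and Pak~\cite{GP} proved that three classes of sequences coincide: sign-free binomial multisums, diagonals of $\N$-rational functions, and sequences counting the tilings of a strip by tiles of possibly irrational size. They conjectured that $C_n$ is not in this class; see also~\cite{Pak}. They also showed that the class has members congruent to $C_n$ modulo any given integer, and members asymptotic to $\kappa C_n$ with $\kappa$ arbitrarily close to~$1$. To our knowledge the conjecture has remained open. Our main result settles it.

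\begin{thm}\label{thm:cat}
The Catalan numbers are not a positive binomial sum. In particular, they are not the diagonal of an $\N$-rational function.
\end{thm}

The Catalan numbers are a sequence of the kind studied by Bostan, Tirrell, Westbury and Zhang~\cite{BTWZ}. They recognise combinatorial sequences as $a_V(n)=\dim(V^{\otimes n})^G$, write these as $\ct(WK^n)$ with $W$ the Weyl denominator and $K$ the character of $V$, and relate different sequences by restricting $V$ to a subgroup. A similar restriction, to a maximal torus, appears here. Modulo a large prime $p$, the number $a_V(pn)$ is the $n$-th term of the sequence for the torus. We show that such congruences cannot turn a positive binomial sum into a sequence of faster growth.

This argument applies to every connected reductive group. Let $V_0\subseteq V$ be the sum of the weight spaces of those weights that occur in some list of weights of $V$ with sum zero. If $G$ is semisimple then $V_0=V$, because each Weyl group orbit has sum zero.

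\begin{thm}\label{thm:inv}
Let $V$ be a finite dimensional representation of a connected reductive complex group $G$. Then $a_V$ is a positive binomial sum if and only if $[G,G]$ acts trivially on $V_0$.
\end{thm}

A second extension of Theorem~\ref{thm:cat} requires no group.

\begin{thm}\label{thm:alg}
Let $f$ be a positive binomial sum whose generating function $F$ is algebraic and not a polynomial, and let $\rho$ be its radius of convergence. Then, for some $\delta>0$,
\[ F(t)\ge\delta\,(\rho-t)^{-1/2}\qquad\text{as }t\to\rho^-. \]
If the Puiseux expansion of $F$ at $\rho$ has an exponent with denominator $q\ge2$, then $-1/2$ can be replaced by $-1+1/q$.
\end{thm}

Finally we consider the reverse comparison. Following a question of Zagier~\cite{Zag}, Bostan, Straub and Yurkevich~\cite{BSY} classified the constant terms with a rational generating function and asked which hypergeometric sequences are constant terms. Integral factorial ratios satisfy the congruences on which their obstructions rest. We show that these ratios can nevertheless fail to be constant terms. The proof reads the generating function as a period of the hypersurfaces $tK=1$, as~\cite{BTWZ} does for $G_2$.

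\begin{thm}\label{thm:fac}
Neither of the integer sequences
\[ A_1(n)=\frac{(8n)!\,n!}{(4n)!\,(3n)!\,(2n)!},\qquad A_2(n)=\frac{(30n)!\,n!}{(15n)!\,(10n)!\,(6n)!} \]
is a constant term.
\end{thm}

The first sequence was proposed as a test case by Straub, and the second is Chebyshev's. Since $A_1$ is a positive binomial sum, neither of our two classes contains the other.

\section{Preliminaries}

This section defines positive binomial sums and sets up reduction modulo a prime. We write $\N=\{0,1,2,\dots\}$.

\begin{defn}\label{def:pbs}
A \emph{positive binomial sum} is a finite sum of sequences of the form
\begin{equation}\label{eq:pbs}
f(n)=\kappa\sum_{\substack{m\in\N^L\\ Bm=b+nc}}w(m),\qquad
w(m)=z_1^{m_1}\cdots z_L^{m_L}\prod_{(i,j)\in\Pi}\binom{m_i+m_j}{m_i}.
\end{equation}
Here $\kappa,z_1,\dots,z_L$ are positive reals, $B$ is an integer matrix, $b$ and $c$ are integer vectors, and $\Pi$ is a finite list of pairs of indices. For each $n$ the sum must have finitely many terms.
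\end{defn}

Linear inequalities, and binomial coefficients with affine arguments, are brought to this form by adding summation variables.

A power series in $x_1,\dots,x_r$ is \emph{subtraction-free} if it is built from monomials with nonnegative real coefficients by sums, products, and the operation $F\mapsto1/(1-F)$ for $F(0)=0$. If the coefficients used are integers, it is \emph{$\N$-rational}. Its \emph{diagonal} is the sequence $[x_1^n\cdots x_r^n]F$. The next lemma is proved in~\cite{GP} for $\N$-rational series.

\begin{lemma}\label{lem:diag}
The diagonal of a subtraction-free series is a positive binomial sum.
\end{lemma}

\begin{proof}
We claim that the array $[x^\nu]F^N$, indexed by $(N,\nu)\in\N\times\N^r$, is a finite sum of arrays $\kappa\sum_m w(m)$. In each of these, $m$ runs over the finitely many solutions of a fixed system of integer affine equations in $(m,N,\nu)$. The claim is clear for a monomial. It passes to sums, products and inverses by the identities
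\begin{align*}
[x^\nu](F+G)^N&=\sum_{i+j=N}\ \sum_{\nu'+\nu''=\nu}\binom{i+j}{i}\,[x^{\nu'}]F^i\;[x^{\nu''}]G^j,\\
[x^\nu](FG)^N&=\sum_{\nu'+\nu''=\nu}[x^{\nu'}]F^N\;[x^{\nu''}]G^N,\\
[x^\nu](1-F)^{-N}&=\mathbf 1_{N=0,\,\nu=0}+\sum_{i+1=N}\ \sum_{j}\binom{i+j}{i}\,[x^\nu]F^j,
\end{align*}
in which all indices are nonnegative. In the last line $[x^\nu]F^j=0$ for $j>|\nu|$. Since weights are positive, such $j$ contribute no solutions. Now take $N=1$ and $\nu=(n,\dots,n)$.
\end{proof}

Let $R\subset\C$ be a finitely generated ring. A \emph{reduction modulo $p$} is a ring homomorphism from $R$ to a finite field $\F$ of characteristic $p$. We use the same symbol for an element and its image.

\begin{lemma}\label{lem:red}
The ring $R$ has a reduction modulo every sufficiently large prime.
\end{lemma}

\begin{proof}
By the Nullstellensatz, $R\otimes\mathbb Q$ maps to a number field. The image of $R$ lies in $\mathcal O[1/N]$ for some $N\geq1$, where $\mathcal O$ is the ring of integers. For $p\nmid N$, reduce modulo a prime above $p$.
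\end{proof}

A given nonzero element can be kept nonzero in all reductions by adjoining its inverse to $R$. The following congruence is well known, and is the main tool of~\cite{BSY}.

\begin{lemma}\label{lem:ct}
Let $W$ and $K$ be Laurent polynomials over $R$. If $p$ exceeds the absolute values of all exponents in $W$, then in every reduction modulo $p$,
\[ \ct(WK^{pn})=\ct(W)\,\ct(K^n)^p\qquad(n\ge0). \]
\end{lemma}

\begin{proof}
All exponents of $(K^n)^p$ are divisible by $p$, so only the constant coefficient of $W$ contributes.
\end{proof}

\section{Invariant sequences}

Figure~\ref{fig:seq} lists some sequences $a_V$, where $U$ is the smallest faithful representation of the group. The rows for $SL(3)$ and $G_2$ come from~\cite{BTWZ}. By Theorem~\ref{thm:inv}, none of these sequences is a positive binomial sum. Subsection~\ref{sub:carry} contains the general obstruction, and the two subsections after it prove Theorems~\ref{thm:cat} and~\ref{thm:inv}.

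\begin{figure}[ht]
\centering
\begin{tabular}{ll|ll|l}
OEIS & name & $G$ & $V$ & first terms\\ \hline
A000108 & Catalan & $SL(2)$ & $U\otimes U$ & $1,1,2,5,14,42$\\
A001006 & Motzkin & $SL(2)$ & $U\oplus\C$ & $1,1,2,4,9,21$\\
A005802 & $1234$-avoiding & $GL(3)$ & $U\otimes U^*$ & $1,1,2,6,23,103$\\
A001181 & Baxter & $SL(3)$ & $U\oplus U^*\oplus2\C$ & $1,2,6,22,92,422$\\
A059710 & $G_2$ invariants & $G_2$ & $U$ & $1,0,1,1,4,10$\\
A108304 & $3$-noncrossing & $G_2$ & $U\oplus2\C$ & $1,2,5,15,52,202$
\end{tabular}
\caption{Some invariant sequences, up to a shift of the index.}\label{fig:seq}
\end{figure}

\subsection{Carries}\label{sub:carry}

It is classical that, modulo $p$, the subsequences $f(pn+k)$ of a diagonal lie in a space of bounded dimension~\cite{Fur,DL}. The new point is that positivity provides spanning sequences that are bounded by $f$ itself.

\begin{prop}\label{prop:carry}
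Let $f$ be a positive binomial sum. There are finitely many nonnegative sequences $h_i$, constants $M$ and $J$, and a finitely generated ring $R_0\subset\R$ containing all terms of $f$ and of the $h_i$, with the following properties.
\begin{itemize}
\item[(a)] For all $i$ and $n$, we have $h_i(n)\le M\bigl(f(n)+\dots+f(n+J)\bigr)$.
\item[(b)] For every reduction $R_0\to\F$ modulo $p$ and every $0\le k<p$, there are $\lambda_i\in\F$ such that
\[ f(pn+k)=\Bigl(\sum_i\lambda_i\,h_i(n)\Bigr)^p\qquad\text{for all }n\ge0. \]
\end{itemize}
\end{prop}

\begin{proof}
Both properties pass to finite sums, so let $f$ be given by~\eqref{eq:pbs} and put $R_0=\mathbb Z[\kappa,z_1,\dots,z_L]$. Since $\binom{i+j}{i}$ is nondecreasing in $i$ and $j$,
\begin{equation}\label{eq:mono}
w(m+u)\ge z^u\,w(m)\qquad(m,u\in\N^L).
\end{equation}
For $0\le i',j'<p$, Lucas' theorem gives
\[ \binom{pi+i'+pj+j'}{pi+i'}\equiv\binom{i+j}{i}\binom{i'+j'}{i'}\pmod p, \]
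both sides being zero when $i'+j'\ge p$. Hence in any reduction modulo $p$,
\begin{equation}\label{eq:lucas}
w(pm+u)=w(m)^p\,w(u)\qquad\bigl(m\in\N^L,\ u\in\{0,\dots,p-1\}^L\bigr).
\end{equation}

Call an integer vector $d$ a \emph{carry} if both of the following hold:
\begin{itemize}
\item[(i)] $Bu=b+kc+pd$ for some prime $p$, some $0\le k<p$ and some $u\in\{0,\dots,p-1\}^L$;
\item[(ii)] $Bm_0=n_0c-d$ for some $m_0\in\N^L$ and $n_0\in\N$.
\end{itemize}
Dividing (i) by $p$ bounds $d$ in terms of $B$, $b$ and $c$ alone. So there are finitely many carries. For each of them set
\[ h_d(n)=\sum_{m\in\N^L,\ Bm=nc-d}w(m). \]

To prove (a), fix a carry $d$ and one choice of $p,k,u,m_0,n_0$ for it. Put $u'=u+(p-1)m_0$ and $j=k+(p-1)n_0$. Then $Bu'=b+jc+d$. Thus $m\mapsto m+u'$ injects the index set of $h_d(n)$ into that of $f(n+j)$. In particular $h_d(n)$ is a finite sum, and~\eqref{eq:mono} gives
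\[ \kappa\,z^{u'}h_d(n)\le f(n+j), \]
where $u'$ and $j$ do not depend on $n$.

To prove (b), let $p$ and $k$ be arbitrary. Write a vector of $\N^L$ as $pm+u$ with $u\in\{0,\dots,p-1\}^L$, and put $d=nc-Bm$. The equation $B(pm+u)=b+(pn+k)c$ is equivalent to $Bu=b+kc+pd$, and when it holds $d$ is a carry. By~\eqref{eq:lucas},
\[ f(pn+k)=\sum_d\Bigl(\kappa\sum_{u:\ Bu=b+kc+pd}w(u)\Bigr)h_d(n)^p\quad\text{in }\F. \]
The coefficient of $h_d(n)^p$ is independent of $n$. Let $\lambda_d$ be its $p$-th root in $\F$.
\end{proof}

\begin{cor}\label{cor:growth}
Let $f$ and $g$ be integer sequences such that, for every sufficiently large prime $p$, we have $f(pn)\equiv g(n)\pmod p$ for all $n$. If $f$ is a positive binomial sum, then for some $J$,
\[ g(n)=O\bigl(f(n)+\dots+f(n+J)\bigr). \]
\end{cor}

\begin{proof}
By (a), it suffices to show that $g$ lies in the real span of the $h_i$. If it does not, there are reals $\gamma_0,\dots,\gamma_N$ with $\sum_n\gamma_nh_i(n)=0$ for all $i$ and $\sum_n\gamma_ng(n)=1$. Adjoin them to $R_0$ and reduce modulo a large prime. By (b),
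\[ g(n)^p=g(n)=f(pn)=\Bigl(\sum_i\lambda_ih_i(n)\Bigr)^p, \]
so $g=\sum_i\lambda_ih_i$ over $\F$. Summing against the $\gamma_n$ gives $1=0$.
\end{proof}

\subsection{Catalan numbers}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
By~\eqref{eq:cat} and Lemma~\ref{lem:ct}, for every prime $p$,
\[ C_{pn}\equiv\binom{2n}{n}=(n+1)\,C_n\pmod p. \]
Also $C_{n+j}\le4^jC_n$. If $C_n$ were a positive binomial sum, Corollary~\ref{cor:growth} would give $(n+1)C_n=O(C_n)$, which is false. The second assertion follows from Lemma~\ref{lem:diag}.
\end{proof}

\subsection{Reductive groups}

We use two standard facts on lattice random walks with finitely many steps spanning a space of dimension $r$~\cite[\S7]{Spi}. The probability of being at the origin at time $n$ is $O(n^{-r/2})$. If the mean is zero and a return is possible at some time $n_0\ge1$, then this probability has exact order $n^{-r/2}$ along the multiples of $n_0$.

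\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $T$ be a maximal torus and $\mathcal W$ the Weyl group. If the convex hull of the weights misses the origin, then $V_0=0$ and $a_V=(1,0,0,\dots)$, so the theorem holds. Otherwise the weights of $V_0$ are those on the smallest face containing the origin. This face is $\mathcal W$-stable, so by averaging it is cut out by a $\mathcal W$-invariant linear form. That form vanishes on the roots, hence $V_0$ is a subrepresentation. Tensors of weight zero lie in $V_0^{\otimes n}$, so $a_V=a_{V_0}$. We may therefore assume that $V=V_0$. The origin is then in the relative interior of the convex hull, whose dimension we call $r$.

Let $K$ be the character of $V$ and put $g(n)=\ct(K^n)=\dim(V^{\otimes n})^T$. If $[G,G]$ acts trivially, then $a_V=g$. This is a positive binomial sum by the multinomial theorem.

Suppose that $[G,G]$ acts nontrivially. Then some root $\alpha$ is a difference of two weights of $V$. Weyl's character formula gives $a_V(n)=\ct(WK^n)$, where $W=\prod_{\beta>0}(1-x^{-\beta})$. Since $\ct(W)=1$, Lemma~\ref{lem:ct} shows that
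\begin{equation}\label{eq:torus}
a_V(pn)\equiv g(n)\pmod p
\end{equation}
for all large primes $p$. We now compare the growth of $a_V$ and $g$.

The function $\xi\mapsto\sum_\mu\dim V_\mu\,e^{\langle\mu,\xi\rangle}$ of a real vector $\xi$ is convex and $\mathcal W$-invariant, and it attains its minimum $\Lambda$. Averaging gives a $\mathcal W$-fixed minimiser $\xi$, on which all roots vanish. The numbers $\pi_\mu=\dim V_\mu\,e^{\langle\mu,\xi\rangle}/\Lambda$ are the step probabilities of a walk of mean zero. Its return probability is $g(n)/\Lambda^n$. Hence, for some $\delta>0$,
\begin{equation}\label{eq:lower}
g(n)\ge\delta\,\Lambda^nn^{-r/2}\qquad\text{for infinitely many }n.
\end{equation}

Put $\phi(\theta)=\sum_\mu\pi_\mu e^{i\langle\mu,\theta\rangle}$. The substitution $x\mapsto e^\xi x$ preserves constant coefficients and fixes $x^\beta$ for every root $\beta$. So Weyl's integration formula, with Haar probability measure on the compact torus, reads
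\[ a_V(n)=\frac{\Lambda^n}{|\mathcal W|}\int\prod_{\beta>0}\bigl|1-e^{i\langle\beta,\theta\rangle}\bigr|^2\,\phi(\theta)^n\,d\theta. \]
Because $\alpha$ is a difference of weights, $|1-e^{i\langle\alpha,\theta\rangle}|^2$ is at most a constant times
\[ 1-|\phi|^2=\sum_{\mu,\nu}\pi_\mu\pi_\nu\bigl(1-\cos\langle\mu-\nu,\theta\rangle\bigr). \]
For $k=\lfloor n/4\rfloor\ge1$ we have $(1-|\phi|^2)|\phi|^n\le k^{-1}|\phi|^{2k}$. The integral of $|\phi|^{2k}$ is the return probability at time $k$ of the walk with steps $\mu-\nu$, and these steps span a space of dimension $r$. Therefore
\[ a_V(n)=O\bigl(\Lambda^nn^{-r/2-1}\bigr). \]
In view of~\eqref{eq:torus} and~\eqref{eq:lower}, Corollary~\ref{cor:growth} shows that $a_V$ is not a positive binomial sum.
\end{proof}

\section{Algebraic sequences}

A general algebraic series need not satisfy a congruence like~\eqref{eq:torus}. Instead we use Proposition~\ref{prop:carry} for all $k$, and transfer the result from $t=0$ to $t=\rho$. The transfer rests on a residue identity of Bostan, Caruso, Christol and Dumas~\cite{BCCD}. We write $E_y=\partial E/\partial y$.

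\begin{lemma}\label{lem:res}
Let $\F$ be a finite field of characteristic $p$ and let $E\in\F[t,y]$. Define $S_{k,l}\in\F[t,y]$ by
\[ yE_yE^{p-1}=\sum_{0\le k,l<p}t^ky^l\,S_{k,l}^{\,p}. \]
The degrees of $S_{k,l}$ in $t$ and in $y$ are at most those of $E$. If $\eta$ is a simple root of $E$ in any field containing $\F(t)$, then
\[ \eta=\sum_{k=0}^{p-1}t^k\left(\frac{S_{k,p-1}(t,\eta)}{E_y(t,\eta)}\right)^p. \]
\end{lemma}

\begin{proof}
The degree bounds are immediate. Divide the defining identity by $E^p$ and take residues at $y=\eta$. The left side gives $\eta$. On the right, the polar part of $(S_{k,l}/E)^p$ is $\bigl(S_{k,l}(t,\eta)/E_y(t,\eta)\bigr)^p(y-\eta)^{-p}$. The residue of $y^l(y-\eta)^{-p}$ is $1$ for $l=p-1$ and $0$ for $l<p-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We have $0<\rho<\infty$, and $\rho$ is a singularity by Pringsheim's theorem. For some $e\ge1$ and all small $s>0$,
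\[ F(\rho-s^e)=\varphi(s)=\sum_{j\ge v}\varphi_js^j,\qquad\varphi_j\in\R,\quad\varphi_v>0. \]
If every exponent $j/e$ that occurs is an integer, then $\rho$ is a pole and we are done. Otherwise fix any $j$ with $\varphi_j\ne0$ and $j/e=a/q$ in lowest terms, where $q\ge2$. It suffices to prove that $v/e\le-1+1/q$.

Let $E\in\R[t,y]$ be an irreducible polynomial with $E(t,F)=0$. For a polynomial $S$ whose degrees are at most those of $E$, put
\[ \Theta_0(S)=\frac{S(t,F)}{E_y(t,F)}\in\R((t)),\qquad
\Theta_\rho(S)=\frac{S(\rho-s^e,\varphi)}{E_y(\rho-s^e,\varphi)}\in\R((s)). \]
These are the expansions of one function at the two ends of the interval $(0,\rho)$. Let $H_i$ be the generating functions of the sequences $h_i$ of Proposition~\ref{prop:carry}. By (a), they converge for $|t|<\rho$ and are $O(F(t))$ as $t\to\rho^-$. Hence, for real $S$ and $\lambda_i$,
\begin{equation}\label{eq:imp}
\Theta_0(S)=\sum_i\lambda_iH_i\quad\Longrightarrow\quad\Theta_\rho(S)\text{ has no term of degree less than }v.
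\end{equation}
Both sides of~\eqref{eq:imp} are homogeneous linear systems in finitely many unknowns, namely the $\lambda_i$ and the coefficients of $S$. The right side has only finitely many nontrivial equations, and each is a finite linear combination of equations on the left.

Enlarge $R_0$ by adjoining:
\begin{itemize}
\item the multipliers in these linear combinations;
\item $\rho$ and the coefficients of $E$ and of $\varphi$;
\item the inverses of $\varphi_j$ and of the lowest nonzero coefficients of $E_y(t,F)$ and $E_y(\rho-s^e,\varphi)$.
\end{itemize}
By Eisenstein's theorem, the coefficients of the algebraic series $\varphi$ lie in a finitely generated ring. So all these numbers lie in a finitely generated ring $R$. After any reduction $R\to\F$, the series $F$ and $\varphi$ remain simple roots of $E$, and~\eqref{eq:imp} holds for $S$ and $\lambda_i$ over $\F$.

By Dirichlet's theorem and Lemma~\ref{lem:red}, there is a reduction modulo a prime $p\equiv a\pmod q$ with $p>\max(e,|j|)$. Every element of $\F((t))$ has a unique expression $\sum_{k=0}^{p-1}t^kG_k^p$. For $F$, Lemma~\ref{lem:res} gives $G_k=\Theta_0(S_{k,p-1})$, while (b) says that $G_k$ is a linear combination of the $H_i$. By~\eqref{eq:imp}, the series $\psi_k=\Theta_\rho(S_{k,p-1})$ lie in $s^v\F[[s]]$. Applying Lemma~\ref{lem:res} to $\varphi$, with $t=\rho-s^e$, gives
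\[ \varphi=\sum_{k=0}^{p-1}(\rho-s^e)^k\,\psi_k^p. \]
Since $\varphi_j\ne0$ in $\F$, it follows that $j=el+pi$ for some integers $l\ge0$ and $i\ge v$. As $p>|j|$, we have $i\le0$. Moreover
\[ p\Bigl(\frac ie-\frac1q\Bigr)=\frac{a-p}{q}-l\in\mathbb Z. \]
The denominator of $i/e-1/q$ divides $e$, which is prime to $p$. So $i/e-1/q$ is an integer, and it is negative. Therefore $v/e\le i/e\le-1+1/q$.
\end{proof}

\begin{cor}
Let $f$ have an algebraic generating function with finite radius of convergence $\rho$. If $f(n)=o(\rho^{-n}n^{-1/2})$, then $f$ is not a positive binomial sum.
\end{cor}

\begin{proof}
The hypothesis gives $F(t)=o\bigl((\rho-t)^{-1/2}\bigr)$ as $t\to\rho^-$.
\end{proof}

This covers the Fuss--Catalan and Schr\"oder numbers, whose polynomial factor is $n^{-3/2}$, and the numbers of rooted planar maps, where it is $n^{-5/2}$.

The exponent $-1+1/q$ is attained whenever $q$ is a power of $2$. Define positive binomial sums by
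\[ f_1(n)=4^{-n}\binom{2n}{n},\qquad f_{k+1}(n)=4^{-n}\sum_{j=0}^n\binom{2n}{n+j}f_k(j). \]
With $\sigma=\sqrt{1-t}$, their generating functions satisfy $F_1=1/\sigma$ and $F_{k+1}(t)=\sigma^{-1}F_k\bigl(\frac{1-\sigma}{1+\sigma}\bigr)$. By induction, $F_k$ is algebraic and has exact order $(1-t)^{-1+2^{-k}}$ at $t=1$.

\section{Factorial ratios}

To prove Theorem~\ref{thm:fac} we first reduce to one variable, and then find an obstruction in the monodromy.

\subsection{Periods}

The next proposition assumes neither positivity nor genericity of the coefficients. Its proof uses the compactification of Duistermaat and van der Kallen~\cite{DvdK}, and the description of a diagonal as an integral over a vanishing cycle~\cite{Del84}.

We need two theorems of Deligne~\cite[\S\S4.1--4.2]{Del71} on the cohomology of a smooth projective family over a smooth connected algebraic curve. The monodromy representation is semisimple. Its invariants form a sub-Hodge structure whose Hodge decomposition is constant under parallel transport.

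\begin{prop}\label{prop:trans}
Let $K$ be a complex Laurent polynomial in $r\ge2$ variables whose Newton polytope has the origin in its interior. Then $F(t)=\sum_n\ct(K^n)t^n$ is transcendental.
\end{prop}

\begin{proof}
Take a smooth projective toric variety whose fan refines the normal fan of the Newton polytope. Resolve the indeterminacy of $\tau=1/K$, leaving unchanged the locus where it is a morphism. This gives $\tau\colon Y\to\mathbb P^1$ with $Y$ smooth and projective. The form $\Omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_r}{x_r}$ has poles only along divisors that define toric valuations~\cite[\S1]{GHK}. Since the origin is interior, $K$ has a pole along each such divisor. So $\Omega$ is holomorphic outside $\tau^{-1}(0)$. For all but finitely many $t\in\C^*$, the fibre $X_t=\tau^{-1}(t)$ is smooth, and the residue $\omega_t$ of $\Omega/(1-tK)$ is a holomorphic $(r-1)$-form on $X_t$.

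Near a torus-fixed point, $\tau$ is a unit times a monomial with positive exponents. Absorbing the unit into one coordinate, we get $\tau=y_1^{m_1}\cdots y_r^{m_r}$ on a polydisc $|y_i|\le\varepsilon$, with all $m_i\ge1$. For small $t>0$, termwise integration shows that the integral of $\Omega/(1-tK)=\tau\Omega/(\tau-t)$ over the torus $|y_i|=\varepsilon$ is $\pm(2\pi i)^rF(t)$. The form $\tau\Omega$ is holomorphic on the polydisc. Taking residues in $y_1$ gives, for a suitable orientation,
\[ (2\pi i)^{r-1}F(t)=\int_{\gamma_t}\omega_t,\qquad
\gamma_t=X_t\cap\{|y_1|<\varepsilon,\ |y_2|=\dots=|y_r|=\varepsilon\}. \]

Replace the radii of $y_2,\dots,y_r$ by $e^{\sigma_2},\dots,e^{\sigma_r}$, where $\sigma$ runs over the simplex
\[ D_t=\Bigl\{\sigma:\ \sigma_i<\log\varepsilon,\ \ \sum_{i\ge2}m_i\sigma_i>\log t-m_1\log\varepsilon\Bigr\}. \]
This gives disjoint cycles in $X_t$, all homologous to $\gamma_t$, each an $m_1$-fold cover of a torus. Let $\eta$ be a holomorphic $(r-1)$-form on $X_t$. Write it as a function times $\frac{dy_2}{y_2}\wedge\dots\wedge\frac{dy_r}{y_r}$, apply the Cauchy--Schwarz inequality on each cycle, and integrate over $\sigma$. We obtain
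\begin{equation}\label{eq:cs}
\operatorname{vol}(D_t)\,\Bigl|\int_{\gamma_t}\eta\Bigr|^2\le M\,\Bigl|\int_{X_t}\eta\wedge\bar\eta\Bigr|,
\end{equation}
with $M$ independent of $t$ and $\eta$. Because $r\ge2$, the volume tends to infinity as $t\to0$.

Let $H_{\rm fin}\subseteq H^{r-1}(X_t,\C)$ consist of the classes with a finite monodromy orbit. On a finite cover of the base it is the space of invariants, so it is a sub-Hodge structure with locally constant Hodge decomposition. Its orthogonal complement $H'$ for a flat polarisation is a complementary, monodromy-stable sub-Hodge structure. If $\eta$ is a flat section of $H_{\rm fin}$ of type $(r-1,0)$, both integrals in~\eqref{eq:cs} are independent of $t$. Hence $\int_{\gamma_t}\eta=0$. The component of $\omega_t$ in $H_{\rm fin}$ has type $(r-1,0)$, so it contributes nothing to $F$.

Thus $F$ is the pairing of $\omega_t$ with a flat section of the dual of $H'$. This pairing turns monodromy into analytic continuation. If $F$ were algebraic, the span of its conjugates would be a subquotient of the dual of $H'$ with finite monodromy, and it is nonzero because $F(0)=1$. By semisimplicity, $H'$ would then meet $H_{\rm fin}$ nontrivially, a contradiction.
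\end{proof}

\subsection{Monodromy}

\begin{prop}\label{prop:two}
Let $a$ be an integer sequence with $a(0)=1$ and $a(pn)\equiv a(n)\pmod p$ for all primes $p$ and all $n$. Suppose that $a$ is a constant term and that its generating function $F$ is algebraic. Then some linear form $\ell$ on the complex span of the conjugates of $F$ takes at most two values on these conjugates, and does not vanish on any of them.
\end{prop}

\begin{proof}
Let $a(n)=\ct(WK^n)$, so that $\ct(W)=1$. By Lemma~\ref{lem:ct}, $a(n)-\ct(K^n)$ vanishes in every reduction modulo a large prime. If it were nonzero, adjoining its inverse would contradict Lemma~\ref{lem:red}. So $a(n)=\ct(K^n)$.

If $F$ is rational there is nothing to prove. Otherwise the Newton polytope of $K$ contains the origin. Discard the monomials outside the smallest face containing the origin, since they do not affect $\ct(K^n)$. After a monomial change of variables, $K$ has $r\ge1$ variables and the origin is interior. Proposition~\ref{prop:trans} forces $r=1$.

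Let $m,m'\ge1$ be the orders of the poles of $K$ at $0$ and $\infty$. Let $x_1(t),\dots,x_{m+m'}(t)$ be the roots of $tK(x)=1$, and let $I$ index the $m$ roots that tend to $0$ with $t$. For a set $J$ of $m$ indices, put
\[ F_J=\sum_{j\in J}\frac{t\,x_j'}{x_j},\qquad e_J=\frac1m\mathbf 1_J-\frac1{m'}\mathbf 1_{J^c}\in\R^{m+m'}. \]
The residue theorem gives $F=F_I$. So the conjugates of $F$ are the $F_J$ with $J$ in the monodromy orbit of $I$.

As $t\to0$, the function $tx_j'/x_j$ tends to the $j$-th coordinate of $e_I$. Suppose that $\sum_Jc_JF_J=0$. Continuing this relation along loops and letting $t\to0$ shows that $\sum_Jc_J\mathbf 1_J$ is orthogonal to $e_{J'}$ for every $J'$ in the orbit. Now $e_J=(1/m+1/m')\mathbf 1_J-\mathbf 1/m'$, and $e_{J'}$ is orthogonal to $\mathbf 1$. So $\sum_Jc_Je_J$ is orthogonal to every $e_{J'}$. It lies in the span of these real vectors, hence it is zero. Therefore $F_J\mapsto e_J$ extends to a linear map, and we let $\ell$ be its first coordinate.
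\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fac}]
Wilson's theorem gives $(pN)!/(p^NN!)\equiv(-1)^N\pmod p$. In both ratios the arguments in the numerator and in the denominator have the same sum, so $A_i(pn)\equiv A_i(n)\pmod p$. We show that each generating function is algebraic and admits no form $\ell$ as in Proposition~\ref{prop:two}.

For $A_1$, put $P(x)=(1+x)^8/\bigl(x^3(1-x)^2\bigr)$, expanded at $x=0$. The substitution $z=x/(1+x)^2$ gives
\[ [x^0]P^n=[z^{3n}](1-4z)^{-n-1/2}=A_1(n). \]
In particular $A_1(n)=\sum_k\binom{8n}{3n-k}\binom{2n-1+k}{k}$ for $n\ge1$, so $A_1$ is a positive binomial sum. Since $P(1/x)=P(x)$, the roots of $tP(x)=1$ are $x_1^{\pm1},\dots,x_4^{\pm1}$, where $x_1,x_2,x_3\to0$ and $x_4\to1$ as $t\to0$. With $u_i=tx_i'/x_i$, the generating function is $u_1+u_2+u_3$, which is algebraic.

A loop around $t=0$ permutes $x_1,x_2,x_3$ cyclically and inverts $x_4$. Its cube inverts $x_4$ alone. The monodromy group is transitive on the roots and preserves the pairs, so it contains each single inversion. Hence all sums $\pm u_i\pm u_j\pm u_k$ with distinct indices are conjugates. If two of the numbers $\ell(u_i)$ are nonzero, then $\ell$ takes at least three values on these sums. If at most one is nonzero, then $\ell$ vanishes on one of them. So $\ell$ cannot exist.

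The generating function $F$ of $A_2$ satisfies a hypergeometric equation of order $8$ whose monodromy group is the Weyl group $\mathcal W$ of $E_8$ in its reflection representation~\cite{BH,RV}. Thus $F$ is algebraic and its conjugates span this representation. Since $-1\in\mathcal W$, the values of $\ell$ would be $\pm c$ with $c\ne0$. The invariants of $\mathcal W$ of degree at most $4$ are polynomials in the quadratic form. So the averages of $\ell(wF)^2$ and $\ell(wF)^4$ over $\mathcal W$ equal their averages over $O(8)$. A coordinate on the unit sphere of $\R^8$ has second moment $1/8$ and fourth moment $3/80$. It follows that $c^4=\frac{12}{5}(c^2)^2$, a contradiction.
\end{proof}

\end{document}
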